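\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Conj}[Theo]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Oc}{\mathcal O}
\newcommand{\TT}{\mathbf T}
\newcommand{\kk}{\mathbf k}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Lc}{\mathcal L}
\newcommand{\rb}{\bar\rho}
\newcommand{\cyc}{\bar\chi_{\mathrm{cyc}}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\car}{char}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
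\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}

\title{The Iwasawa Main Conjecture for non-Eisenstein\\ self-dual modular motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Kato's Iwasawa Main Conjecture for the central twist of a newform
$f\in S_k(\Gamma_0(N))$ at every odd prime $p$ where its residual representation is
absolutely irreducible. Nothing else is assumed: $p=3$ is allowed, and the weight, the
level, the reduction type at $p$ and the size of the residual image are arbitrary. In the
same generality we prove the conjecture with coefficients in the full $p$-adic Hecke
algebra. The proof shows that the failure of the conjecture is measured by one element of
a local ring, and that this element is a unit at a point obtained by level raising.
\end{abstract}

\section{Introduction}

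Fix an odd prime $p$. We normalize the $p$-adic Galois representation $V(f)$ of a newform
$f$ of weight $k$ as in \cite{Kato}, so that $V(f)(k/2)$ is its own Tate dual when $f$ has
trivial character. Our first result is the following.

\begin{Theo}\label{TheoA}
Let $f\in S_k(\Gamma_0(N))$ be a newform of weight $k\geq2$ whose residual representation
$\rb_f$ is absolutely irreducible. Then the Iwasawa Main Conjecture
(Conjecture~\ref{IMC}) holds for $V(f)(k/2)$ and for $V(f)(k/2+(p-1)/2)$.
\end{Theo}

Fouquet and Wan \cite[Theorem 1.1]{FW} treat the central twist under two further
hypotheses. The first is that the semisimplification of $\rb_f|G_{\Q_p}$ is not of the form
$\chi\oplus\chi\cyc$. (They also exclude $\chi\oplus\chi$, which cannot occur.) The second
is that $f$ is non-split Steinberg at a prime $\ell\neq p$ where $\rb_f$ is ramified. This
forces the image of $\rb_f$ to have order divisible by $p$, and it fails for all forms of
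level one and all elliptic curves with integral $j$-invariant. Theorem~\ref{TheoA} removes
both hypotheses. In particular it covers dihedral and exceptional residual images, and the
prime $3$, whatever the reduction type.

\subsection{The Iwasawa Main Conjecture for modular motives}

\subsubsection{The conjecture and its history}

Let $\Oc$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer
$\varpi$ and residue field $\F$. We enlarge it when necessary. Let $\Gamma$ be the Galois
group of the cyclotomic $\Z_p$-extension $\Q_\infty/\Q$. For a Galois representation $T$
over a complete local ring $A$, put $A_\Iw=A[[\Gamma]]$ and $T_\Iw=T\otimes_AA_\Iw$, where
$G_\Q$ acts on $A_\Iw$ by the inverse of the tautological character. Write $T^-$ for the
$(-1)$-eigenspace of complex conjugation.

A \emph{modular lattice} is a stable lattice $T\subset V(f)(j)$ with absolutely irreducible
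reduction, where $j\in\Z$ and $f$ is a newform of weight at least $2$ and of any character.
Kato \cite[Theorem 12.5]{Kato} attaches to it a zeta morphism
\[
z(T):T^-\longrightarrow H^1(\Z[1/p],T_\Iw)[1/p],
\]
characterized by the relation between its dual exponentials and the critical values of the
twists of $f$.

\begin{Conj}\label{IMC}
The morphism $z(T)$ takes values in $H^1(\Z[1/p],T_\Iw)$, and
\[
\car H^2(\Z[1/p],T_\Iw)=\car\bigl(H^1(\Z[1/p],T_\Iw)/\Oc_\Iw\,z(T)(T^-)\bigr).
\]
\end{Conj}

This statement depends only on $f$ and on $j$ modulo $p-1$. Kato's
\cite[Conjecture 12.10]{Kato} is the conjunction of these $p-1$ statements.

Kato proved one divisibility, integrally when the image of Galois is large. Skinner and
Urban \cite{SU} proved the other for ordinary forms with a residually ramified Steinberg
prime. At good ordinary primes $p\geq5$, the ramification hypothesis was removed by
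Burungale, Castella and Skinner \cite{BCS} for elliptic curves and by Xu \cite{Xu1} in
higher weight. Xu \cite{Xu2} then replaced the large image hypothesis by absolute
irreducibility over $\Q(\mu_p)$. At good non-ordinary primes, Burungale, Skinner, Tian and
Wan \cite{BSTW} treat semistable elliptic curves with $a_p=0$. Castella, Liu and Wan
\cite{CLW} treat the central twist of $p$-regular forms of squarefree level and weight
$k<p$, under a root number condition if $k>2$. For arbitrary reduction type there are the
theorem of Fouquet and Wan, and Nakamura's theorem \cite{Nak} that the conjecture passes
between congruent forms under hypotheses which include $\mu=0$.

\subsubsection{The main theorems}

Let $\rb:G_\Q\to\GL_2(\F)$ be modular and absolutely irreducible. Let $\Sigma$ be a finite
set of primes containing $p$ and the primes where $\rb$ ramifies. Let $\TT=\TT^\Sigma$ be
the associated $p$-adic Hecke algebra and $T_\Sigma$ its Galois representation. The
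fundamental line is the free $\TT_\Iw$-module of rank one
\[
\Delta_\Sigma=\Det^{-1}_{\TT_\Iw}\RG(G_\Sigma,T_{\Sigma,\Iw})\otimes_\TT(T_\Sigma^-)^{-1}.
\]
Each of its elements defines a morphism $T_\Sigma^-\to H^1(G_\Sigma,T_{\Sigma,\Iw})$, as
recalled in Section~\ref{SubLines}. We write $z_\Sigma(T)$ for Kato's morphism with the
Euler factors at $\Sigma$ removed.

\begin{Theo}\label{TheoB}
Suppose that $\det\rb=\cyc$. Then $\Delta_\Sigma$ has a unique basis whose associated
morphism specializes to $z_\Sigma(T_x)$ at every classical point $x$ of $\TT$. Moreover,
Conjecture~\ref{IMC} holds for every modular lattice lifting $\rb$.
\end{Theo}

This is the main conjecture with coefficients in the Hecke algebra, formulated in
\cite[\S3.4]{FW}; we keep the cyclotomic variable separate, as in \cite{Nak}.
In \cite[Theorem 1.8]{FW} it is proved, under the two hypotheses above, after restriction
of scalars to a power series subring.

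\begin{Cor}\label{CorC}
\begin{enumerate}
\item If $p=3$, the whole of \cite[Conjecture 12.10]{Kato} holds for every $f$ as in
Theorem~\ref{TheoA}.
\item Conjecture~\ref{IMC} holds for $T_pE$ whenever $E/\Q$ is an elliptic curve with
$E[p]$ irreducible. In particular, Kobayashi's signed main conjectures over $\Q_\infty$
hold for every $E/\Q$ with good reduction at $p$ and $a_p=0$.
\item For $f$ as in Theorem~\ref{TheoA}, the Bloch--Kato Selmer group of $V(f)(k/2)$
vanishes if and only if $L(f,k/2)\neq0$.
\end{enumerate}
\end{Cor}

We do not prove Conjecture~\ref{IMC} when $\det\rb\neq\cyc$. For $p\geq5$ and $f$ of
trivial character, this leaves $p-3$ classes of $j$. For these we obtain only one
divisibility and the reduction of the conjecture to a single lift of $\rb$
(Corollary~\ref{CorProp}).

\subsection{Outline of the proof}

At a classical point $x$, the quotient of the two sides of Conjecture~\ref{IMC} is
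generated by an element $\delta(x)$. In Section~\ref{SecLines} we show that the
$\delta(x)$ are the values of a single $\delta\in\TT_\Iw$. We twist by characters of
auxiliary prime conductor until the matrix computing Galois cohomology becomes generic to
first order. Its kernel is then spanned, to any desired precision, by its vector of maximal
minors. The choice of the primes by Bockstein maps and commutators is due, for coefficients
in a discrete valuation ring, to \cite{OAI}, to Fan and Wan, and to Xu; see
\cite[\S\S1.5, 1.7]{Xu2}. We use it with many primes at once and over non-normal rings,
where it detects congruences between forms.

Since $\TT_\Iw$ is local, it remains to prove that $\delta$ is a unit at one point. The
plan of starting from crystalline points is that of \cite{FW}, where a whole fiber of such
points is needed. One point suffices for us, so we can create the Steinberg prime by level
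raising (Section~\ref{SecHecke}). In Section~\ref{SecCrys} we deduce the conjecture at this
point from the Eisenstein divisibility on $\mathrm U(3,1)$. As in \cite{FW,BSTW,CLW}, the
link is a Beilinson--Flach class. We make the comparison through a determinant, so that no
Fontaine--Laffaille condition is needed.

Two of our main inputs are taken from preprints: the Eisenstein divisibility of \cite{FW}
(Theorem~\ref{TheoFW}) and the interpolation theorem of Colmez and Wang \cite{CW}
(Theorem~\ref{TheoCW}). The main theorem of \cite{FW} is not used.

\subsubsection*{Notations}

The mod $p$ cyclotomic character is $\cyc$. The Galois group of the maximal extension of
$\Q$ (resp.\ of a number field $K$) unramified outside $\Sigma$ and $\infty$ is $G_\Sigma$
(resp.\ $G_{K,\Sigma}$). Linear and Pontryagin duals are written $(-)^*$ and $(-)^\vee$.
For $T$ over a domain and a prime $q\neq p$, we put
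$P_q(T)=\det(1-\mathrm{Fr}_q\mid V^*(1)^{I_q})$, where $V$ is the generic fiber of $T$ and
$\mathrm{Fr}_q$ is a geometric Frobenius. Thus
\[
z_\Sigma(T)=\prod_{q\in\Sigma\setminus\{p\}}P_q(T_\Iw)\cdot z(T).
\]

\section{Classical points of $p$-adic Hecke algebras}\label{SecHecke}

\subsection{Density}

The ring $\TT=\TT^\Sigma$ is the $\rb$-component of the algebra of Hecke operators outside
$\Sigma$ acting on the completed cohomology of modular curves. The tame level is supported
on $\Sigma$ and sufficiently divisible \cite[\S2.1]{FW}. It is a complete noetherian local
$\Oc$-algebra. A point $x:\TT\to\Oc_x$ is \emph{classical} if
$T_x=T_\Sigma\otimes_\TT\Oc_x$ is a modular lattice. Every modular lattice which lifts
$\rb$ and is unramified outside $\Sigma$ arises in this way. We call $x$ \emph{good} if its
newform has level prime to $p$.

The $\GL_2(\Z_p)$-algebraic vectors are dense in completed cohomology
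\cite[Proposition 5.4.1]{Eme}, and $\TT$ is compact. Therefore
\begin{equation}\label{EqDense}
\TT\hookrightarrow\prod_{x\text{ good}}\Oc_x
\qquad\text{and}\qquad\TT=\varprojlim A,
\end{equation}
where $A$ runs over the images of $\TT$ in the finite subproducts. Each $A$ is local,
reduced, and finite free over $\Oc$.

\subsection{An auxiliary crystalline point}

\begin{Prop}\label{PropSeed}
Suppose that $\det\rb=\cyc$. There are a newform $g\in S_k(\Gamma_0(N))$ and a prime
$\ell$ with the following properties.
\begin{enumerate}
\item We have $p\nmid N$, and the reduction of $V(g)(k/2)$ is $\rb$.
\item The polynomial $X^2-a_p(g)X+p^{k-1}$ has a root $\alpha$ with
$v_p(\alpha)<(k-1)/2$. If $\rb|G_{\Q_p}$ is not absolutely irreducible, then
$v_p(\alpha)=0$.
\item We have $\ell\,\|\,N$, $a_\ell(g)=-\ell^{k/2-1}$ and $\ell\equiv-1\bmod 8pN/\ell$.
The representation $\rb$ is unramified at $\ell$.
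\end{enumerate}
\end{Prop}

\begin{proof}
\emph{Small weight.} For some $j$, the twist $\rb(-j)$ comes from a mod $p$ eigenform of
weight $k_0\in[2,p+1]$ and level $M$ prime to $p$ (\cite[Theorem 2.1]{Rib2},
\cite[Theorem 3.4]{Edi}). Comparing determinants shows that its character is trivial and
that $k_0\equiv2j\bmod p-1$. We may assume $4\mid M$. Then $\Gamma_0(M)$ has no elliptic
elements, so the eigenvalues lift to an eigenform $g_0\in S_{k_0}(\Gamma_0(M))$. If
$\rb|G_{\Q_p}$ is not absolutely irreducible, every lift of weight $k_0$ and level prime to
$p$ is ordinary \cite[Theorem 2.6]{Edi}.

\emph{Level raising.} Choose $\ell\nmid pM$ whose Frobenius is a complex conjugation in
$\Q(\rb,\mu_{8pM})$. Then $\ell\equiv-1\bmod 8pM$, and the Hecke polynomial of $g_0$ at
$\ell$ is congruent to $X^2-1$. Put $u=(-1)^j$. We claim that there is an eigenform
$g_1\in S_{k_0}(\Gamma_0(M\ell))$, new at $\ell$ and congruent to $g_0$, with
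$a_\ell(g_1)\equiv u$. We recall Ribet's argument \cite{Rib1} in order to keep track of
the sign.

Let $H$ and $H'$ be the first cohomology groups of $Y_0(M)$ and $Y_0(M\ell)$ with
coefficients in $\mathrm{Sym}^{k_0-2}\Oc^2$, localized at the non-Eisenstein maximal ideal
of $g_0$ away from $pM\ell$. They are free over $\Oc$. As $k_0-2<p$, they carry perfect
pairings for which the Hecke operators are self-adjoint. By Ihara's lemma
\cite{Rib1,Dia}, the degeneracy map $i:H\oplus H\to H'$ is injective modulo $\varpi$. Its
composite with its adjoint is $U_\ell^2-\ell^{k_0-2}$ followed by an automorphism.

Let a subscript $u$ denote the summand on which $U_\ell-u$ is topologically nilpotent.
Then $(H\oplus H)_u\neq0$, and the pairing is perfect on $H'_u$. If $H'_u$ contained no
form new at $\ell$, then $i$ would identify $(H\oplus H)_u$ with $H'_u$. But
$U_\ell^2-\ell^{k_0-2}$ is topologically nilpotent on $(H\oplus H)_u$, so the pulled-back
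pairing is not perfect. This proves the claim.

\emph{Change of weight.} Stabilize the newform of $g_1$ at a root of smallest slope $s$.
This gives a point $y$ on the cuspidal eigencurve of trivial tame character \cite{Buz}.
The weight map is open. Hence any neighborhood of $y$ contains points of every weight
$k\equiv k_0\bmod(p-1)p^m$, provided that $m$ is large. As $p$ is odd and
$k_0\equiv2j\bmod p-1$, we may also require $k\equiv2j\bmod2(p-1)$ and $k>2s+2$.

Such a point, close enough to $y$, has slope $s$ and residual representation $\rb(-j)$. It
is classical by \cite{Col}, and it is old at $p$ because $s\neq(k-2)/2$. Its newform $g$
has level dividing $M\ell$ and satisfies (1) and (2).

The Galois representations form a continuous family near $y$, and the one at $y$ is
ramified at $\ell$. Thus we may assume that $V(g)$ is ramified at $\ell$. Then
$\ell\,\|\,N$ and $a_\ell(g)=\pm\ell^{k/2-1}$. The trace of a lift of $\mathrm{Fr}_\ell$ is
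$(1+\ell)a_\ell$ for both $g$ and $g_1$. By continuity we may therefore assume
$a_\ell(g)\equiv u=(-1)^{k/2}\equiv-\ell^{k/2-1}$. This gives (3).
\end{proof}

\section{Fundamental lines and zeta elements over Hecke algebras}\label{SecLines}

In this section the determinant of $\rb$ is arbitrary.

\subsection{Review of the results of Kato and Colmez--Wang}

If $G$ is a finite abelian quotient of $G_\Q$, we write $T[G]$ for the twist of $T$ by the
inverse of the tautological character of $G$. For a character $\psi$ of $G$, we write
$T_\psi$ for the specialization of $T[G]$ at $\psi$.

\begin{Theo}[Kato]\label{TheoKato}
Let $T$ be a modular lattice unramified outside $\Sigma$ and let $\gamma$ be a basis of
$T^-$.
\begin{enumerate}
\item The module $H^1(G_\Sigma,T_\Iw)=H^1(\Z[1/p],T_\Iw)$ is free of rank one, and
$H^2(G_\Sigma,T_\Iw)$ is torsion. The class $\loc_pz(T)(\gamma)$ is not torsion.
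\item If the newform has level prime to $p$, the left side of Conjecture~\ref{IMC} divides
the right side in $\Oc_\Iw[1/p]$.
\item There are an integer $c$ and a finite set $\Sigma'\supset\Sigma$ with the following
property. Let $Q$ be a finite set of primes outside $\Sigma'$, with product $m$, and let
$G$ be a $p$-group quotient of $\Gal(\Q(\mu_m)/\Q)$. Then some class in
$\varpi^{-c}H^1(G_{\Sigma\cup Q},T[G]_\Iw)\otimes_{\Oc_\Iw}(\Oc_\Iw)_{(\varpi)}$
specializes to $z_{\Sigma\cup Q}(T_\psi)(\gamma)$ at every character $\psi$ of $G$.
\end{enumerate}
\end{Theo}

Parts (1) and (2) are \cite[Theorems 12.4, 12.5 and 13.5]{Kato}. Part (3) is the Euler
system of \cite[13.3]{Kato}. Indeed, \cite[13.9]{Kato} defines $z(T)(\gamma)$ as a fixed
linear combination of two integral classes, divided by explicit factors which are units at
$(\varpi)$. Apply the same formula over $\Q(\mu_{mp^\infty})$. By
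\cite[Theorems 6.6 and 9.7]{Kato}, after removal of the Euler factors at $\Sigma$, the
$\psi$-component has the dual exponentials which characterize
$z_{\Sigma\cup Q}(T_\psi)(\gamma)$.

\begin{Theo}[Colmez--Wang {\cite[\S0.3]{CW}}]\label{TheoCW}
Suppose that $\rb|G_{\Q_p}$ is not scalar. There is a $\TT$-linear map
$\zeta_\Sigma:T_\Sigma^-\to H^1(\Q_p,T_{\Sigma,\Iw})$ which specializes to
$\loc_p\circ z_\Sigma(T_x)$ at every classical point $x$.
\end{Theo}

This map is obtained from the modular symbol $(0,\infty)$ and the integral factorization
of completed cohomology. We need only this local statement. Under further hypotheses at $p$
it also follows from \cite[Theorem 1.1]{Nak}.

\subsection{Fundamental lines}\label{SubLines}

Let $R$ be a local ring and let $C=[R^{h+1}\xrightarrow{M}R^h]$ be a complex in degrees $1$
and $2$. The vector $\mu(M)$ of signed maximal minors lies in $\ker M$; for $h=0$ it is
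$1$. This defines a map $\Det^{-1}C\to H^1(C)$ which commutes with base change. Its image
$R\mu(M)$ does not depend on the model of $C$. If $R$ is a discrete valuation ring and
$H^2(C)$ is torsion, the Smith normal form gives
\begin{equation}\label{EqSmith}
R\mu(M)=\mathrm{Fitt}(H^2(C))\cdot H^1(C).
\end{equation}

Galois cohomology complexes are perfect and commute with base change \cite{Nek}. As $\rb$
is odd and irreducible, $\RG(G_\Sigma,T_{\Sigma,\Iw})$ has a model of the above form. Fix
one, and let $\mu\in H^1(G_\Sigma,T_{\Sigma,\Iw})$ be its vector of minors. Fix also a
basis $\gamma$ of $T_\Sigma^-$. For a classical point $x$, Theorem~\ref{TheoKato}(1) allows
us to define $\delta(x)\in\Frac\Oc_{x,\Iw}$ by
\begin{equation}\label{EqDelta}
z_\Sigma(T_x)(\gamma_x)=\delta(x)\,\mu_x.
\end{equation}

\begin{Lem}\label{LemDefect}
Conjecture~\ref{IMC} holds for $T_x$ if and only if $\delta(x)$ is a unit of
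$\Oc_{x,\Iw}$. If $x$ is good, then $\delta(x)\in\Oc_{x,\Iw}[1/p]$.
\end{Lem}

\begin{proof}
Write $T=T_x$. The localization sequence reads
\[
0\to H^2(\Z[1/p],T_\Iw)\to H^2(G_\Sigma,T_\Iw)\to
\bigoplus_{q\in\Sigma\setminus\{p\}}H^2(\Q_q,T_\Iw)\to0.
\]
By local duality, $P_q(T_\Iw)$ generates $\car H^2(\Q_q,T_\Iw)$. Apply \eqref{EqSmith} at
each height one prime. The Euler factors cancel, and $\delta(x)$ generates the quotient of
the right side of Conjecture~\ref{IMC} by the left side, as fractional ideals. Both claims
follow, the second by Theorem~\ref{TheoKato}(2).
\end{proof}

\begin{Theo}\label{TheoInt}
Suppose that $\rb|G_{\Q_p}$ is not scalar. There is an element $\delta\in\TT_\Iw$ which
specializes to $\delta(x)$ at every classical point $x$.
\end{Theo}

Since $\TT_\Iw$ is local and $\Sigma$ is arbitrary, this has the following consequence.

\begin{Cor}\label{CorProp}
Suppose that $\rb|G_{\Q_p}$ is not scalar. For every modular lattice $T$ lifting $\rb$, the
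morphism $z(T)$ is integral and the left side of Conjecture~\ref{IMC} divides the right
side. If the conjecture holds for one such lattice, it holds for all of them.
\end{Cor}

The rest of this section proves Theorem~\ref{TheoInt}.

\subsection{Auxiliary primes}

Let $\kk=\Frac\F_\Iw\simeq\F((t))$. Put $\V=\rb_\Iw\otimes\kk$ and $\W=\V^*(1)$, with the
pairing $\langle\,,\rangle:\V\times\W\to\kk(1)$. An element of $G_\Q$ with non-trivial image
in $\Gamma$ has transcendental eigenvalues on $\V$, on $\W$ and on their Tate twists. Every
decomposition group at a finite prime contains such an element. Local and global duality
therefore give the following facts, which also hold with $\V$ and $\W$ exchanged.
\begin{itemize}
\item[(a)] The complex $\RG(\Q_q,\V)$ is acyclic for $q\neq p$. For $q=p$ its cohomology
is concentrated in degree $1$.
\item[(b)] The groups $H^i(\V)=H^i(G_\Sigma,\V)$ do not change when $\Sigma$ is enlarged.
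\item[(c)] The dual of $H^2(\V)$ is
$H^1_{\mathrm{str}}(\W)=\ker(H^1(\W)\to H^1(\Q_p,\W))$.
\end{itemize}
For a prime $q\notin\Sigma$ with $q\equiv1\bmod p$, choose a surjection
$\psi_q:\Gal(\Q(\mu_q)/\Q)\to\F_p$. By (b), cup product with $\psi_q$ defines a map
$B_q:H^1(\V)\to H^2(\V)$. The next lemma is a variant of the argument described in
\cite[\S1.5]{Xu2}.

\begin{Lem}\label{LemPrimes}
Let $n\geq1$ and let $\Sigma'\supset\Sigma$ be finite. The maps $B_q$, for $q\notin\Sigma'$
and $q\equiv1\bmod p^n$, span $\Hom_\kk(H^1(\V),H^2(\V))$. The same holds for $\W$.
\end{Lem}

\begin{proof}
The two cases are symmetric. Let $a$ and $b$ be cocycles on $G_\Sigma$ representing classes
in $H^1(\V)$ and $H^1_{\mathrm{str}}(\W)$. At each prime $r$ there is a unique
$\beta_r\in\W$ with $b|G_{\Q_r}=d\beta_r$. The group $H^2(G_\Sigma,\kk(1))$ injects into the
sum of its localizations at $\Sigma$, so $a\cup b=d\phi$ for a continuous cochain $\phi$.
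Explicitly,
\begin{equation}\label{EqPhi}
\phi(\sigma\tau)=\phi(\sigma)+\sigma\phi(\tau)-\langle a(\sigma),\sigma b(\tau)\rangle.
\end{equation}
The cochain $\epsilon_r=\phi+a\cup\beta_r$ is a cocycle on $G_{\Q_r}$, and so defines an
element of $\Q_r^\times\otimes\kk$. After changing $\phi$ by a class in
$\Z[1/\Sigma]^\times\otimes\kk$, we may assume that $\epsilon_r$ has valuation zero for all
$r\in\Sigma$.

Since $\psi_q\cup a\cup b=-d(\psi_q\cup\phi)$, the Poitou--Tate pairing of $B_qa$ with $b$
is, up to sign,
\[
\sum_{r\in\Sigma\cup\{q\}}\mathrm{inv}_r(\psi_q\cup\epsilon_r).
\]
The terms with $r\in\Sigma$ vanish because $\psi_q$ is unramified there. At $q$, the
cocycle $\epsilon_q$ is an unramified homomorphism and $\psi_q$ is ramified. The pairing is
thus the value at a Frobenius at $q$ of
\[
\Phi(\sigma)=\phi(\sigma)+\langle a(\sigma),\sigma(\sigma-1)^{-1}b(\sigma)\rangle,
\]
multiplied by a non-zero constant independent of $a$ and $b$. The function $\Phi$ is
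continuous on the non-empty open set $U\subset G_\Sigma$ of elements which fix $\mu_{p^n}$
and have non-trivial image in $\Gamma$.

Choose bases $(a_i)$ of $H^1(\V)$ and $(b_j)$ of $H^1_{\mathrm{str}}(\W)$, with associated
functions $\Phi_{ij}$. If the lemma fails, Chebotarev's theorem gives a non-zero matrix
$(c_{ij})$ such that $\sum c_{ij}\Phi_{ij}=0$ on $U$.

Let $H\subset G_\Sigma$ be the subgroup fixing $\Q(\rb,\mu_{p^\infty})$. The cocycles
restrict to homomorphisms on $H$. For $x,y\in H$ they therefore vanish at
$\tau=(yx)^{-1}xy$. For $\sigma\in U$, formula \eqref{EqPhi} gives
\[
\Phi(\sigma\tau)-\Phi(\sigma)=\phi(\tau)=\langle a(y),b(x)\rangle-\langle a(x),b(y)\rangle.
\]
Hence $S(x,y)=\sum c_{ij}\langle a_i(x),b_j(y)\rangle$ is symmetric on $H\times H$.

Choose $\sigma_0$ fixing $\Q(\rb,\mu_p)$ and with non-trivial image in $\Gamma$. It acts on
$\V$ and $\W$ by scalars $s$ and $s^{-1}$, with $s^2\neq1$. Replacing $x$ by
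$\sigma_0x\sigma_0^{-1}$ multiplies $S(x,y)$ by $s$ and $S(y,x)$ by $s^{-1}$. Therefore
$S=0$.

The element $\sigma_0$ is central in $G_\Sigma/H$, so $H^1(G_\Sigma/H,\V)=0$. The
restrictions $a_i|H$ are thus linearly independent. The span of the vectors $(a_i(x))_i$,
for $x\in H$, is a subrepresentation of $\bigoplus_i\V$. As $\V$ is absolutely irreducible,
it is the whole sum. The same holds for the $b_j$. Now $S=0$ forces all $c_{ij}$ to vanish,
which is a contradiction.
\end{proof}

\subsection{Generic matrices}

Let $(B,\mathfrak n)$ be a noetherian local ring with residue field $\kk$. Let $Q$ be a
finite set, $G=(\Z/p^n\Z)^Q$ and $R=B[G]$. Write $1+u_q$ for the standard generators of
$G$. Filter $R$ by the ideals
\[
F^j=\sum_{2a+b\geq j}\mathfrak n^a\,(u_q:q\in Q)^b,
\]
and filter free modules coordinatewise. An $h\times(h+1)$ matrix $M$ with entries in $F^1$
is \emph{generic} if the images of its entries in $F^1/F^2=\bigoplus_q\kk u_q$ are linearly
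independent.

\begin{Lem}\label{LemMatrix}
Let $M$ be generic and $n\geq h$.
\begin{enumerate}
\item If $My=0$, then $y\in R\mu(M)+F^n$.
\item If $a\in R$ and $a\mu(M)\in F^n$, then $a\in F^{n-h}$.
\item If ${}^tMy=0$, then $y\in F^n$.
\end{enumerate}
\end{Lem}

\begin{proof}
The relation $(1+u_q)^{p^n}-1$ lies in $(p,u_q)^{n+1}$. Hence, in degrees at most $n$, the
graded ring of $R$ agrees with $(\gr_{\mathfrak n}B)\otimes_\kk\kk[u]$, where
$\mathfrak n/\mathfrak n^2$ has degree $2$.

Let $L$ be the linear part of $M$. Its entries are independent variables, so its maximal
minors are non-zero and have no common factor. Thus ${}^tL$ is injective and
\[
0\to\kk[u]\xrightarrow{\mu(L)}\kk[u]^{h+1}\xrightarrow{L}\kk[u]^h
\]
is exact. Both facts survive tensoring over $\kk$ with $\gr_{\mathfrak n}B$. The vector
$\mu(M)$ lies in $F^h$ and has initial form $\mu(L)$. Parts (2) and (3) follow by taking
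initial forms.

For (1), suppose that $y\in F^j$ with $j<n$. Its image in degree $j$ is killed by $L$, so
it is a multiple of $\mu(L)$. Subtracting a multiple of $\mu(M)$ puts $y$ in $F^{j+1}$ and
keeps it in $\ker M$. We conclude by induction on $j$.
\end{proof}

\subsection{Proof of Theorem \ref{TheoInt}}

Fix a quotient $A$ as in \eqref{EqDense} and put $T=T_\Sigma\otimes_\TT A$. The ring
$D=A\otimes_\Oc(\Oc_\Iw)_{(\varpi)}$ is noetherian and local, with maximal ideal
$\mathfrak n$ and residue field $\kk$. A subscript $D$ will denote $\otimes_{A_\Iw}D$. Fix a
minimal model $[D^{h+1}\to D^h]$ of $\RG(G_\Sigma,T_\Iw)_D$, so that $h=\dim H^2(\V)$. The
classes $z_\Sigma(T_x)(\gamma_x)$ at the points of $A$ form a vector $z\in D^{h+1}[1/p]$.
We first show that
\begin{equation}\label{EqGoal}
z\in D\mu.
\end{equation}

\emph{Step 1: the auxiliary complexes.} Take $\Sigma'$ large enough for
Theorem~\ref{TheoKato}(3) at every point of $A$. Let $n>h+\dim H^2(\W)$. By
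Lemma~\ref{LemPrimes}, there is a finite set $Q$ of primes $q\equiv1\bmod p^n$ outside
$\Sigma'$ such that the $B_q$ span, both for $\V$ and for $\W$. Let $G=(\Z/p^n\Z)^Q$ be the
corresponding Galois group, and let $R=D[G]$. Put
\[
C=\RG(G_{\Sigma\cup Q},T[G]_\Iw)_D,\qquad
C'=\RG(G_{\Sigma\cup Q},(T[G]_\Iw)^*(1))_D.
\]
Choose minimal models over $R$, with matrices $M$ and $M'$. The connecting map of the first
order twist by $\psi_q$ is cup product with $\psi_q$. So the coefficient of $u_q$ in the
linear part of $M$ is $B_q$, up to a non-zero scalar. Hence $M$ is generic, and so is $M'$.

\emph{Step 2: the auxiliary class.} The ring $A$ has finite index in its normalization. By
Theorem~\ref{TheoKato}(3), there is therefore an integer $c\geq1$, \emph{independent of $n$
and $Q$}, and a class $y\in H^1(C)=\ker M$ which specializes to
$\varpi^cz_{\Sigma\cup Q}(T_{x,\psi})(\gamma_x)$ at each point $(x,\psi)$ of $A[G]$.

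The ring $A[G]$ is reduced and $\Oc$-flat, and all its points are classical. Thus $T[G]$ is
a specialization of $T_{\Sigma\cup Q}$. Theorem~\ref{TheoCW} for $\Sigma\cup Q$ provides a
class $\zeta\in H^1(\Q_p,T[G]_\Iw)_D$. This module is free over $R$ by (a), so its elements
are determined by their specializations. Hence $\loc_py=\varpi^c\zeta$.

\emph{Step 3: the class modulo $\varpi^c$.} The image $\bar y$ of $y$ in $H^1(C/\varpi^c)$
is locally trivial at $p$ by Step 2, and at all other primes by (a). It therefore comes from
$H^1(C_c/\varpi^c)$, where $C_c$ is the compactly supported version of $C$. By global
duality \cite[Chapter 5]{Nek}, $C_c$ has a model in degrees $1$ and $2$ with matrix
${}^tM'$. The map $C_c\to C$ is given by $R$-linear maps between the models.
Lemma~\ref{LemMatrix}(3), applied to $M'$ over $B=D/\varpi^c$, shows that $\bar y\in F^n$.

\emph{Step 4: proof of \eqref{EqGoal}.} By Lemma~\ref{LemMatrix}(1) over $B=D$, we have
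$y\equiv a\mu(M)\bmod F^n$ for some $a\in R$. Step 3 and Lemma~\ref{LemMatrix}(2) over
$D/\varpi^c$ give $a\in\varpi^cR+F^{n-h}$. Hence
\[
y\in\varpi^cR\mu(M)+F^n.
\]
Apply the augmentation $R\to D$. By (b) and Nakayama's lemma, it turns the model of $C$
into a minimal model of $\RG(G_\Sigma,T_\Iw)_D$, which is isomorphic to the fixed one. It
sends $y$ to $\varpi^cz$ times the Euler factors at $Q$, and these are units in $D$. Thus
\[
\varpi^cz\in\varpi^cD\mu+\mathfrak n^{\lceil n/2\rceil}D^{h+1}.
\]
This holds for all large $n$. Krull's intersection theorem now gives \eqref{EqGoal}.

\emph{Step 5: passage to $\TT$.} By \eqref{EqGoal}, the family of the $\delta(x)$ at the
points of $A$ lies in $D$. By Lemma~\ref{LemDefect} it lies in $A_\Iw[1/p]$. As $A$ is free
over $\Oc$, the intersection of these two rings is $A_\Iw$. Passing to the limit in
\eqref{EqDense}, we get $\delta\in\TT_\Iw$ with the required values at all good points.

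Let $\mathfrak q$ be the kernel of $\TT_\Iw\to\F_\Iw$. By (a), the module
$H^1(\Q_p,T_{\Sigma,\Iw})_{\mathfrak q}$ is free. Its elements $\zeta_\Sigma(\gamma)$ and
$\delta\loc_p\mu$ agree at the good points, so they are equal by \eqref{EqDense}.
Specialize this equality at an arbitrary classical point $x$. By
Theorem~\ref{TheoKato}(1), the class $\loc_p\mu_x$ is not torsion. So the value of $\delta$
at $x$ is $\delta(x)$.\qed

\section{The crystalline case}\label{SecCrys}

From now on $\det\rb=\cyc$. Then $\rb|G_{\Q_p}$ is not scalar. Indeed, a mod $p$ character
of $G_{\Q_p}$ has order dividing $p-1$ on inertia, so its square cannot be $\cyc$. Thus
Theorem~\ref{TheoInt} applies to $\rb$ and to its quadratic twists.

Let $g$, $\ell$ and $\alpha$ be as in Proposition~\ref{PropSeed}, and let
$\beta=p^{k-1}/\alpha$. Let $T\subset V(g)(k/2)$ be a stable lattice. We assume that
$\Sigma$ contains the primes dividing $N$. Put $K=\Q(\sqrt{-\ell})$, with quadratic
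character $\chi_K$, and let $g'=g\otimes\chi_K$ and $T'=T\otimes\chi_K$. Every prime
dividing $2pN/\ell$ splits in $K$; write $p=v\bar v$. Since $K$ is ramified at $\ell$ and
$\rb$ is not, $\rb|G_K$ is absolutely irreducible.

\subsection{The Greenberg--Iwasawa divisibility}

Let $\Gamma_K$ be the Galois group of the $\Z_p^2$-extension of $K$. Put
$\Lambda_K=\Oc^{\mathrm{ur}}[[\Gamma_K]]$, where $\Oc^{\mathrm{ur}}$ is the completed
maximal unramified extension of $\Oc$, and let $T_K$ be the corresponding deformation of
$T$. Cohomology groups and duals are formed over $\Oc[[\Gamma_K]]$, and scalars are then
extended to $\Lambda_K$.

Let $\mathbf h$ be the CM Hida family attached to the $\Z_p$-extension of $K$ unramified
outside $\bar v$ \cite[\S4.4.1]{FW}. Its coefficient ring is $\Z_p[[Y]]$. We have
$\Lambda_K=\Oc^{\mathrm{ur}}_\Iw[[Y]]$, and $Y=0$ is the cyclotomic line.

Let $X$ be the Pontryagin dual of the group of classes in $H^1(G_{K,\Sigma},T_K^\vee(1))$
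which are trivial at every place above $\Sigma$ other than $v$. Let $\mathcal F$ generate
$\car X$, with $\mathcal F=0$ if $X$ is not torsion. Let $\Lc^\Gr$ be the Greenberg
$p$-adic $L$-function of $V(g)(k/2)$ over $K$, as in \cite{FW}. It is Hida's
Rankin--Selberg $p$-adic $L$-function of $\mathbf h\otimes g$, with $\mathbf h$ dominant,
multiplied by the class number of $K$ and by the anticyclotomic Katz $p$-adic $L$-function.
It is a non-zero element of $\Lambda_K$.

\begin{Theo}[Fouquet--Wan {\cite[Theorem 1.12 and Appendix B]{FW}}]\label{TheoFW}
Let $g\in S_k(\Gamma_0(N))$ be a newform of even weight with $p\nmid N$. Let $K$ be an
imaginary quadratic field in which $2$ and $p$ split. Assume the following.
\begin{enumerate}
\item The representation $\rb_g|G_K$ is absolutely irreducible.
\item Either $g$ is ordinary at $p$, or $\rb_g|G_{\Q_p}$ is absolutely irreducible.
\item Some prime dividing $N$ does not split in $K$. Every such prime $\ell$ is ramified
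in $K$ and satisfies $\ell\,\|\,N$ and $a_\ell(g)=-\ell^{k/2-1}$.
\end{enumerate}
Then $\Lc^\Gr$ divides $\mathcal F$ in $\Lambda_K$.
\end{Theo}

This theorem does not ask that $\rb_g$ be ramified at $\ell$. Our pair $(g,K)$ satisfies
its hypotheses.

\subsection{Regulators and Beilinson--Flach elements}

For functions, the symbol $\sim$ means equality up to a unit of $\Lambda_K$. For numbers it
means equality up to a $p$-adic unit.

\paragraph{Periods.} View the realizations of $g$ inside the cohomology of the modular
curve of level $\Gamma_1(N)$. Let $\langle\,,\rangle$ be the Poincar\'e pairing, normalized
on coefficients by $\langle x^{k-2},y^{k-2}\rangle=\langle x,y\rangle^{k-2}$. It is
alternating and compatible with the comparison isomorphisms. Choose algebraic Betti classes
$\gamma^\pm$, of signs $\pm$, which form a basis of $T(-k/2)$. Put
$d=\langle\gamma^+,\gamma^-\rangle$. Let $\omega$ be the de Rham class of $g$, and write
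its period as $\Omega^+\gamma^++\Omega^-\gamma^-$. Pairing this period with its complex
conjugate gives
\begin{equation}\label{EqPeriods}
d\,\Omega^+\Omega^-\sim\pi^{2k-2}\|g\|^2,\qquad
\|g\|^2=\int_{\Gamma_1(N)\backslash\mathfrak H}|g|^2y^{k-2}\,dx\,dy.
\end{equation}
As $v_p(\alpha)<k-1$, there is a unique $\eta\in\mathbf D=D_{\mathrm{cris}}(V(g))$ with
$\varphi\eta=\alpha\eta$ and $\langle\omega,\eta\rangle=1$.

Let $\chi$ be a finite order character of $\Gamma$ of conductor $p^n>1$, viewed as a point
of the line $Y=0$. Let $\tau(\chi)$ be its Gauss sum and let $V_\chi$ be the specialization
of $T_\Iw[1/p]$ at $\chi$. Let $L(g,\chi)$ be the value at $0$ of the $L$-function of
$V_\chi^*(1)$. It is the central value of a twist of $g$. Define $L(g',\chi)$ in the same
way, and put
\[
e(\chi)=(k/2-1)!\;p^{nk/2}\alpha^{-n}\tau(\chi)^{-1}.
\]

\paragraph{Regulators.} Let $\Hc\supset\Lambda_K$ be the ring of analytic functions on the
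product of the cyclotomic open disc with a small closed disc around $Y=0$. For $w\mid p$,
let
\[
\mathcal R_w:H^1(K_w,T_K)\longrightarrow\Hc\otimes\mathbf D
\]
be the two-variable Perrin-Riou regulator \cite{LZ1} of $V(g)(k-1)$, transported to $T$ by
twisting. On $Y=0$ it is the cyclotomic regulator. Put
\[
a_w=\langle\mathcal R_w(-),\eta\rangle,\qquad b_w=\langle\mathcal R_w(-),\omega\rangle.
\]
Then $(a_w\wedge b_w)(x\wedge y)=\pm\langle\mathcal R_wx,\mathcal R_wy\rangle$. Let
$\lambda\in\Hc$ be the product of Perrin-Riou's logarithms $\ell_0\ell_1\cdots\ell_{k-2}$ at
$v$, transported by the same twist.

\begin{Theo}[Benois--Berger \cite{BB}, Loeffler--Venjakob--Zerbes \cite{LVZ}]\label{TheoEps}
Let $\xi_v$ be a basis of $\Det^{-1}\RG(K_v,T_K)$, viewed in
$\bigwedge^2H^1(K_v,T_K)\otimes\Frac\Lambda_K$. Then
$(a_v\wedge b_v)(\xi_v)\sim d\lambda$.
\end{Theo}

This is the integrality of the local $\varepsilon$-isomorphism, valid for crystalline
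representations of any weight. It says that $\lambda^{-1}\bigwedge^2\mathcal R_v$ sends
$\xi_v$ to a basis of the lattice in $\bigwedge^2\mathbf D$ defined by $\bigwedge^2T$. The
pairing takes the value $d$ on such a basis, up to a unit.

\begin{Theo}[Explicit reciprocity laws \cite{KLZ,LZ2,Loe}]\label{TheoBF}
There are a class $\kappa\in H^1(G_{K,\Sigma},T_K)\otimes\Frac\Hc$, a function
$\Lc_\alpha\in\Hc$ and a non-zero $\mathcal B\in\Oc^{\mathrm{ur}}[[Y]][1/Y]$ such that
\[
a_v(\kappa)=0,\qquad a_{\bar v}(\kappa)\sim\Lc_\alpha,\qquad
\mathcal B\,b_v(\kappa)\sim\lambda\Lc^\Gr.
\]
For every $\chi$ as above,
\begin{equation}\label{EqRankin}
\Lc_\alpha(\chi)\sim e(\chi)^2\,\frac{L(g,\chi)L(g',\chi)}{\pi^k\|g\|^2}.
\end{equation}
\end{Theo}

We explain how this statement matches the references. The class $\kappa$ is the
Beilinson--Flach class of $g_\alpha$ and $\mathbf h$, divided by its smoothing factor. It is
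moved to $K$ by Shapiro's lemma, using the basis formed by Ohta's generator of the ordinary
line of $\mathbf h$ and its complex conjugate. The first equality is
\cite[Theorem 7.1.2]{LZ2}. The other two are the reciprocity law (\cite[Theorem B]{KLZ},
\cite[Theorem 7.1.5]{LZ2}) for the two orderings of $g$ and $\mathbf h$. For this CM family
they are written out in \cite[\S4.5.2]{FW}; see also \cite{BSTW,CLW}. They apply because
$\alpha\neq\beta$ and $\alpha$ has non-critical slope, and they need no bound on $k$.

The function $\Lc_\alpha$ is the Rankin--Selberg $p$-adic $L$-function with $g$ dominant,
multiplied by $(1-\beta/\alpha)(1-\beta/p\alpha)$. This is the factor by which $\eta$
differs from the specialization of its Coleman family. Formula \eqref{EqRankin} is the
interpolation formula \cite{Loe} at the weight one Eisenstein point of $\mathbf h$; compare
\cite[\S4.5.2]{FW}. The factor $\lambda$ appears because the references first twist the rank
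one subobject of weight $k-1$ to weight $0$. Finally, $\mathcal B$ compares the Katz
$p$-adic $L$-function with the periods of $\mathbf h$ and does not depend on $g$. Its
integrality up to a power of $Y$ is the integrality lemma of \cite[\S4.5.2]{FW}.

\subsection{The Iwasawa Main Conjecture for the auxiliary form}

\begin{Prop}\label{PropCrys}
Conjecture~\ref{IMC} holds for $T$.
\end{Prop}

\begin{proof}
Write \eqref{EqDelta} for $T$ and $T'$ as $z_1=\delta_1\mu_1$ and $z_2=\delta_2\mu_2$. By
Theorem~\ref{TheoInt}, both $\delta_1$ and $\delta_2$ lie in $\Oc_\Iw$. Let $P\in\Lambda_K$
be the product of the Euler factors $P_w(T_K)$ at the places $w\nmid p$ above $\Sigma$. Its
restriction to $Y=0$ is $\prod_{q\in\Sigma\setminus\{p\}}P_q(T_\Iw)P_q(T'_\Iw)$.

By Theorem~\ref{TheoKato}(1) and Rohrlich's theorem \cite[Theorem 13.5]{Kato}, we can
choose a non-trivial $\chi$ of finite order with
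\[
H^2(G_{K,\Sigma},V_\chi)=0,\qquad P(\chi)L(g,\chi)L(g',\chi)\neq0.
\]
After localization at the point $\chi$, the complex $\RG(G_{K,\Sigma},T_K)$ is then a free
module of rank two in degree $1$. A basis $\xi$ of $\Det^{-1}\RG(G_{K,\Sigma},T_K)$ thus
defines an element of $\bigwedge^2H^1(G_{K,\Sigma},T_K)\otimes\Frac\Lambda_K$ which is
regular at $\chi$. We compute the function
\[
\mathcal A=(a_v\wedge a_{\bar v})(\xi),
\]
which is also regular at $\chi$, in two ways.

\emph{Computation in two variables.} Consider the Poitou--Tate sequence
\[
H^1(G_{K,\Sigma},T_K)\to H^1(K_v,T_K)\to X\to H^2(G_{K,\Sigma},T_K)\to
\bigoplus_{w\mid\Sigma}H^2(K_w,T_K)\to0.
\]
The decomposition groups above $p$ are open in $\Gamma_K$. Hence, at every height one prime
of $\Lambda_K$, the local complexes above $p$ are free of rank two in degree $1$. The last
term of the sequence therefore has characteristic ideal $(P)$. Taking lengths at height one
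primes gives $\loc_v\xi\sim\mathcal FP\,\xi_v$; both sides vanish if $X$ is not torsion. By
Theorem~\ref{TheoEps},
\begin{equation}\label{EqLocal}
(a_v\wedge b_v)(\xi)\sim d\lambda\mathcal FP.
\end{equation}

The three linear forms $a_v$, $a_{\bar v}$, $b_v$ are defined on a space of dimension two
over $\Frac\Hc$, and $a_v(\kappa)=0$. Therefore
\[
(a_v\wedge a_{\bar v})(\xi)\cdot b_v(\kappa)=(a_v\wedge b_v)(\xi)\cdot a_{\bar v}(\kappa).
\]
Substituting \eqref{EqLocal} and Theorem~\ref{TheoBF}, we obtain
\begin{equation}\label{EqTwo}
\mathcal A\sim dP\Lc_\alpha\,\theta,\qquad\text{where}\quad
\theta=\mathcal B\mathcal F/\Lc^\Gr.
\end{equation}
By Theorem~\ref{TheoFW}, $\theta$ lies in $\Lambda_K[1/Y]$. As
$P(\chi)\Lc_\alpha(\chi)\neq0$, formula \eqref{EqTwo} shows that $\theta$ is regular at
$\chi$. So it has no pole along $Y=0$, and $\theta\in\Lambda_K$.

\emph{Computation at $\chi$.} By Shapiro's lemma, $\xi(\chi)$ is
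$\mu_1(\chi)\wedge\mu_2(\chi)$ up to a unit. The localizations at $v$ and $\bar v$ agree on
the cohomology of $T$ and are opposite on that of $T'$. As $p$ is odd,
\[
\delta_1(\chi)\delta_2(\chi)\mathcal A(\chi)\sim a_v(z_1)(\chi)\,a_v(z_2)(\chi).
\]
Kato's reciprocity law \cite[Theorems 12.5 and 16.6]{Kato} expresses the right side in terms
of $L$-values. The twisting correspondence identifies the realizations of $g$ and $g'$ over
$K$. It exchanges the two signs in Betti cohomology and changes the de Rham class by the
Gauss sum $\sqrt{-\ell}$, which is a $p$-adic unit. The periods which occur for $z_1$ and
$z_2$ are thus $\Omega^+$ and $\Omega^-$ in some order, up to units. We find
\[
\delta_1(\chi)\delta_2(\chi)\mathcal A(\chi)\sim
P(\chi)e(\chi)^2\,\frac{\pi^{k-2}L(g,\chi)L(g',\chi)}{\Omega^+\Omega^-}
\sim dP(\chi)\Lc_\alpha(\chi),
\]
where the last step uses \eqref{EqPeriods} and \eqref{EqRankin}.

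\emph{Conclusion.} Comparison with \eqref{EqTwo} gives
$\delta_1(\chi)\delta_2(\chi)\theta(\chi)\sim1$. All three factors are integral, so
$\delta_1(\chi)$ is a unit. Hence $\delta_1$ is a unit of the local ring $\Oc_\Iw$, and
Lemma~\ref{LemDefect} completes the proof.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{TheoB}]
By Propositions~\ref{PropSeed} and~\ref{PropCrys}, Conjecture~\ref{IMC} holds for one
modular lattice lifting $\rb$. By Corollary~\ref{CorProp}, it holds for all of them.

Now let $\Sigma$ be arbitrary. By Lemma~\ref{LemDefect}, the element $\delta$ of
Theorem~\ref{TheoInt} is a unit at the classical points. It is therefore a unit of the
local ring $\TT_\Iw$. The choices made in Section~\ref{SubLines} define a basis of
$\Delta_\Sigma$ whose morphism is $\gamma\mapsto\mu$. Its product with $\delta$ is again a
basis, and it has the required specializations by \eqref{EqDelta}. Uniqueness follows from
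\eqref{EqDense} and the non-vanishing of the $\mu_x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoA}]
The reduction of $V(f)(j)$ has determinant $\cyc^{\,1-k+2j}$. This equals $\cyc$ for
$j=k/2$ and for $j=k/2+(p-1)/2$. Apply Theorem~\ref{TheoB}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorC}]
(1) For $p=3$, the two values of $j$ in Theorem~\ref{TheoA} exhaust the classes modulo
$p-1$.

(2) An odd irreducible two-dimensional representation in odd characteristic is absolutely
irreducible, so Theorem~\ref{TheoA} applies to the newform of $E$. At a good supersingular
prime, $E[p]$ is irreducible. When $a_p=0$, the signed conjectures are equivalent to Kato's
by \cite[Theorem 7.4]{Kob}.

(3) Put $V=V(f)(k/2)$. If $L(f,k/2)\neq0$, then $H^1_f(\Q,V)=0$ by
\cite[Theorem 14.2]{Kato}. Conversely, suppose that $H^1_f(\Q,V)=0$. By purity, the local
cohomology of $V$ vanishes away from $p$, the group $H^2(\Q_p,V)$ vanishes, and the kernel
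of the dual exponential is $H^1_f(\Q_p,V)$. Global duality then gives $H^2(G_\Sigma,V)=0$.
Hence the vector of minors is non-zero at the trivial character of $\Gamma$. By
Theorem~\ref{TheoA}, so is Kato's class. This class does not lie in $H^1_f(\Q,V)$, so its
dual exponential is non-zero. That dual exponential is a multiple of $L(f,k/2)$.
\end{proof}

\end{document}
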